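\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,latexsym,enumerate}
\usepackage{theorem}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\qed}{\hfill $\Box$ \par\medskip}
\title{\bf Maximal Real Entropy and Hyperbolicity\\ on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove a dichotomy for dissipative real surface automorphisms whose entropy is carried by the real locus. Away from the periodic curves, either all periodic points are real, or the automorphism is uniformly hyperbolic and its Fatou set consists of two copies of $\C^2$. It follows that Lehmer's automorphism, which has the least positive entropy, satisfies Axiom A, as do all of McMullen's real Coxeter automorphisms with a cuspidal cubic. We also construct families of arbitrarily large dimension and entropy to which the theorem applies.
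\end{abstract}

\section{Introduction}
An automorphism of a rational surface that preserves an anticanonical curve multiplies a meromorphic $2$-form by a constant, called its determinant. In the examples of McMullen \cite{M}, Bedford-Kim \cite{BK} and Uehara \cite{U}, the determinant is a Galois conjugate of a Salem number $\lambda$, and the entropy is $\log\lambda$. The conjugates on the unit circle give rise to Siegel disks and other rotation domains, while the real conjugates $\lambda^{\pm1}$ give maps that contract or expand volume. For the latter, McMullen \cite{M} found attracting basins of full measure, and Bedford-Kim \cite{BK} and Diller-Kim \cite{DK} showed in many cases that the real locus carries all of the entropy. The action on the homology and the fundamental group of the real locus is studied in \cite{DK,KK,KP}, and Diller-Kim ask for a finer description of the dynamics when the homological growth is maximal. These works do not decide whether the dynamics is hyperbolic, even for the automorphism of least entropy. Our aim is to answer this question by a general theorem.

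Let $F$ be an automorphism of positive entropy on a smooth projective surface $X$, let $Y$ be the union of its periodic curves, and put $M:=X\setminus Y$. We call $F$ {\it dissipative} if there is a compact invariant set $K\subset M$ that attracts every compact subset of $M$, and $|\det DF|<1$ on $K$ with respect to some volume form. If $X$ and $F$ are defined over $\R$, we write $\sigma$ for the complex conjugation and put $\Sigma:=X(\R)$. We say that $F$ has {\it maximal real entropy} if $h_{\rm top}(F|_\Sigma)=h_{\rm top}(F)$. The {\it Fatou set} is the set where the forward iterates form a normal family.

\begin{theorem}\label{thm:main1}
Let $F$ be a dissipative real automorphism with maximal real entropy. Then either every periodic point in $M$ is real, or all of the following hold.
\begin{enumerate}[(1)]
\item There are exactly two non-real periodic points $s_\pm$ in $M$, and they are attracting. Their basins $B_\pm$ under $F^2$ are biholomorphic to $\C^2$. The Fatou set is $B_+\cup B_-$, and it has full measure.
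\item The set $\Lambda:=K\cap\Sigma$ is uniformly hyperbolic, of saddle type, and topologically mixing, and periodic points are dense in it. It is the support of the measure of maximal entropy, and it attracts every real point of $M$.
\item The non-wandering set of $F|_M$ is $\Lambda\cup\{s_+,s_-\}$.
\end{enumerate}
\end{theorem}

Thus one non-real periodic point determines the global dynamics. We make no claim of hyperbolicity in the first alternative; an automorphism all of whose periodic points are real is given in \cite{DK}.

The closest earlier results are due to Bedford-Smillie \cite{BS1,BS2} for real H\'enon maps of maximal entropy, and to Cantat \cite{C3} for affine cubic surfaces. For H\'enon maps of maximal entropy all periodic points are real, and hyperbolicity can fail through a tangency. These works rely on a nonnegative Green function, which does not exist on a compact surface.

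Next we apply Theorem \ref{thm:main1} to the standard examples. For $n\ge10$, let $F_n$ be the automorphism of a blowup of $\PP^2$ at $n$ points that realizes the Coxeter element of the Weyl group, preserves a cuspidal cubic, and has real determinant less than $1$ (see \cite{M,BK} and Section \ref{sec:cox}). The entropy of $F_{10}$ is the logarithm of Lehmer's number $1.17628\ldots$, which is the least positive entropy of any automorphism of a compact complex surface \cite{M}.

\begin{theorem}\label{thm:main2}
For every $n\ge10$, the automorphism $F_n$ satisfies Axiom A and has no cycles. Its non-wandering set consists of a source and a saddle on the cubic, a mixing basic set in the real locus, and a non-real attracting cycle of period two. The basin of this cycle is the whole Fatou set.
\end{theorem}

The second alternative of Theorem \ref{thm:main1} also occurs in continuous families. Let $m_1,\dots,m_k\ge2$ be integers with $\sum_i(1-1/m_i)>2$, and take $\delta\in(0,1)$ with
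\begin{equation}\label{eq:rho}
\sum_{i=1}^k\rho_i=1+\delta,\qquad \rho_i:=\frac{\delta-\delta^{m_i}}{1-\delta^{m_i}}.
\end{equation}
Such a $\delta$ exists, as one sees by comparing the two sides at $\delta=0$ and as $\delta\to1$.

\begin{theorem}\label{thm:main3}
For any distinct $p_1,\dots,p_k\in\C$, the map $f(x_0,x_1)=(x_1,x_2)$ defined by
\begin{equation}\label{eq:rec}
\frac{1}{x_1-x_2}+\frac{\delta}{x_1-x_0}=\sum_{i=1}^k\frac{\rho_i}{x_1-p_i}
\end{equation}
lifts to a dissipative automorphism of a rational surface, with entropy $\log(1/\delta)>\log(k-3)$ when $k\ge4$, and with entropy $\log(1/\delta)$ for every $k\ge 3$. If the $p_i$ are real, then it has maximal real entropy and satisfies (1)--(3) of Theorem \ref{thm:main1}. Its non-wandering set in $M$ remains hyperbolic under small complex perturbations of the $p_i$.
\end{theorem}

The proof of Theorem \ref{thm:main1} studies the two half-planes into which the real line cuts an unstable manifold. The iterates of $F$ are normal on these half-planes. Combining a reflection principle for local maximum sets with the rigidity of the Green currents, we show that every non-real point of $K$ converges to $s_+$ or $s_-$. The time needed to reach these points then takes the place of the Green function.

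Section \ref{sec:pre} collects preliminaries. In Section \ref{sec:main} we derive Theorem \ref{thm:main1} from three propositions, whose proofs occupy Sections \ref{sec:pp1}--\ref{sec:pp3}. Theorems \ref{thm:main2} and \ref{thm:main3} are proved in Sections \ref{sec:cox} and \ref{sec:star}.

\section{Preliminary}\label{sec:pre}
Let $h_{\rm top}(F)=\log\lambda>0$, and normalize $dd^c$ by $dd^c\log|z|=[z=0]$. We abbreviate plurisubharmonic to psh. The following facts go back to \cite{BLS} for H\'enon maps. For surfaces they are proved in \cite{C1,DS,Du} and surveyed in \cite{C2}.
\begin{enumerate}[(P1)]
\item The action of $F^*$ on $H^{1,1}(X)$ has simple eigenvalues $\lambda^{\pm1}$, with nef eigenclasses $\theta^\pm$ such that $\theta^+\cdot\theta^->0$. The other eigenvalues have modulus one. An irreducible curve is periodic if and only if it is orthogonal to $\theta^++\theta^-$. There are finitely many such curves, and their intersection matrix is negative definite.
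\item The class $\theta^\pm$ contains a unique closed positive current $T^\pm$. It has continuous potentials, and $F^*T^\pm=\lambda^{\pm1}T^\pm$.
\item After normalization, $\mu=T^+\wedge T^-$ is the unique measure of maximal entropy. It is mixing and hyperbolic, it has no mass on curves, and saddle points are dense in its support. Its conditional measures on unstable manifolds are given by the slices of $T^+$. In particular, for $\mu$-almost every $x$, the slice of $T^+$ on $W^u(x)$ is supported in $\supp\mu$.
\item Let $\gamma:\C\to X$ be holomorphic, and let $\chi\ge0$ be a test function with $\int\chi\,\gamma^*T^->0$. Then the currents $R_n=\lambda^{-n}(F^{-n}\circ\gamma)_*\chi$ converge to a positive multiple of $T^+$, and the masses of $dR_n$ and $dd^cR_n$ tend to zero.
\item If $F$ is real and has maximal real entropy, then $\supp\mu\subset\Sigma$ (\cite[Corollary 8.3]{C2}).
\end{enumerate}

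\begin{lemma}\label{lem:phi}
There are a K\"ahler form $\omega$, an effective $\R$-divisor $D$ with support $Y$, and a continuous function $\phi:X\to[-\infty,\infty)$, finite exactly on $M$, such that
\begin{equation}\label{eq:phi}
dd^c\phi=\omega+[D]-T^+-T^-.
\end{equation}
\end{lemma}
\pf By negative definiteness, there is a divisor $D_0$ that has a positive coefficient and a negative degree on each component of $Y$. The class $\theta=\theta^++\theta^-$ is nef and big, so it is the sum of an ample class and an effective $\R$-divisor $E$. For small $\varepsilon>0$, the class $\theta-\varepsilon D_0$ has positive square and positive degree on all curves not contained in $E$. By (P1), it also has positive degree on the finitely many components of $E$. Hence it is ample by the Nakai-Moishezon criterion \cite{CP}. Put $D=\varepsilon D_0$, take a K\"ahler form $\omega$ in $\theta-D$, and let $\phi$ be a potential of the right side of (\ref{eq:phi}). Its continuity follows from (P2). \qed

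Suppose that $F$ is dissipative. Then $K$ has volume zero, and hence $Y\ne\emptyset$. If $x\notin K$, then $F^{-n}(x)$ leaves every compact subset of $M$, and so tends to $Y$. The objects $Y$, $K$, $T^\pm$ and $\mu$ do not change when $F$ is replaced by an iterate.

We call a holomorphic map $g$ from a planar open set to $K$ {\it null} if $g^*T^+=g^*T^-=0$. If $g$ is null, then so is $F^n\circ g$ for all $n\in\Z$.

\begin{lemma}\label{lem:null}
The null maps on a given open set form a compact family. If a null map on a connected open set meets the basin of an attracting fixed point, then its image lies in that basin.
\end{lemma}
\pf Limits of null maps are null, because the potentials are continuous. If the family were not normal, Zalcman's rescaling lemma would give a nonconstant null map $g:\C\to K$. Then $\phi\circ g$ would be bounded with $dd^c(\phi\circ g)=g^*\omega$, contrary to Liouville's theorem. For the second assertion, the maps $F^n\circ g$ form a normal family, and they converge to the fixed point on an open set. Hence they do so everywhere. \qed

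\begin{lemma}\label{lem:leaf}
Let $F$ be as in Theorem \ref{thm:main1}. After replacing $F$ by an iterate, there are a real saddle fixed point $p\in K$ lying in a horseshoe, a number $\kappa>1$, and an injective holomorphic immersion $\psi:\C\to K$ onto $W^u(p)$ such that
\[
\psi(0)=p,\qquad F(\psi(z))=\psi(\kappa z),\qquad \psi(\bar z)=\sigma(\psi(z)).
\]
We have $\psi^*T^-=0$. The measure $\psi^*T^+$ charges every neighborhood of $0$, and $\psi$ maps its support into $\supp\mu$. In particular, $\psi$ is null on $\C\setminus\R$.
\end{lemma}
\pf By (P3) and (P5), $\mu$ is a hyperbolic measure of positive entropy for $F|_\Sigma$. Katok's theorem \cite[Supplement]{KH} gives a real saddle point $p\in M$, lying in a horseshoe, whose stable manifold meets $W^u(x)$ transversally for a set of $x$ of positive measure. Pass to an iterate that fixes $p$ and has positive multipliers there, and let $\psi$ be a real linearizing parametrization of $W^u(p)$. Its image lies in $K$, since backward orbits on it converge to $p$.

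Multiplication by $\kappa$ enlarges disks, while it divides the measure $\psi^*T^-$ by $\lambda$. So this measure vanishes. By Lemma \ref{lem:null}, or directly by Liouville's theorem applied to $\phi\circ\psi$, we have $\psi^*T^+\ne0$. By homogeneity it charges every neighborhood of $0$.

By the inclination lemma, each compact part of $W^u(p)$ is a uniform limit of holomorphic disks in the manifolds $F^n(W^u(x))$. The slices of $T^+$ converge along these disks, so (P3) gives the assertion on the support. Finally, $\psi^{-1}(\Sigma)=\R$ because $\psi$ is injective. \qed

We end this section with the criterion for dissipativity used in our examples.

\begin{lemma}\label{lem:diss}
Let $\Omega$ be a meromorphic $2$-form without zeros whose polar set is $Y$, and suppose that $F^*\Omega=\delta\Omega$ with $0<\delta<1$. Assume that every invariant measure on $Y$ is supported on fixed points, and that $|\det DF|>\delta$ at all fixed points in $Y$. Then $F$ is dissipative.
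\end{lemma}
\pf Fix a Hermitian metric. The function $\varrho=1/\|\Omega\|$ is continuous, vanishes exactly on $Y$, and satisfies $\varrho\circ F=\delta^{-1}|\det DF|\,\varrho$. The function $\log(\delta^{-1}|\det DF|)$ has positive integral for every invariant probability measure on $Y$. Hence $\varrho\circ F^j\ge2\varrho$ near $Y$ for some $j\ge1$. For small $\varepsilon$, the set $\{\varrho\ge\varepsilon\}$ is therefore a trapping region for $F^j$, and every compact subset of $M$ enters it. Its maximal invariant set is the required $K$, and the volume form $\Omega\wedge\bar\Omega$ is contracted. \qed

\section{Automorphisms with Maximal Real Entropy}\label{sec:main}
In this section and in Sections \ref{sec:pp1}--\ref{sec:pp3}, $F$ satisfies the hypotheses of Theorem \ref{thm:main1}. We replace $F$ by an iterate whenever convenient, and keep the notation of Lemma \ref{lem:leaf}.

\begin{definition}[see \cite{Sl}]
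A locally closed set $Z\subset X$ is a {\it local maximum set} if no smooth strictly psh function, defined near a point of $Z$, has a local maximum on $Z$ at that point.
\end{definition}

A finite union of local maximum sets, all closed in $X\setminus\Sigma$, is again a local maximum set. The following rigidity property is proved in Section \ref{sec:pp1}.

\begin{proposition}\label{prop:rigid}
Let $Z\subsetneq K$ be a closed set with $F(Z)=Z=\sigma(Z)$.
\begin{enumerate}[(1)]
\item There is a smooth strictly psh function on a neighborhood of $Z$.
\item If $Z\setminus\Sigma$ is a local maximum set, then $Z\subset\Sigma$.
\end{enumerate}
\end{proposition}

By (1) and Liouville's theorem, {\it $\psi(\C)$ is dense in $K$}. We verify the hypothesis of (2) by means of the next lemma.

\begin{lemma}\label{lem:crit}
Let $Z\subset K$ be closed. Suppose that for every $a\in Z\setminus\Sigma$, every compact $C\subset K\setminus Z$ and every $\varepsilon>0$, there is a subharmonic function $h\le\varepsilon$ on $\C\setminus\R$ such that
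\begin{enumerate}[(i)]
\item $h(z)\le-1/\varepsilon$ whenever $\psi(z)\in C$, and
\item $h(z_j)\ge-\varepsilon$ for some sequence with $\psi(z_j)\to a$.
\end{enumerate}
Then $Z\setminus\Sigma$ is a local maximum set.
\end{lemma}
\pf Suppose that a strictly psh function $v$ has a local maximum on $Z$ at $a\notin\Sigma$. Subtracting a small multiple of the squared distance to $a$, we may assume that the maximum is strict. Choose a ball $U$ about $a$ with $\overline U\cap\Sigma=\emptyset$, and $\eta>0$, such that $v<v(a)-\eta$ on $Z\cap\partial U$. Apply the hypothesis to $C=\{x\in K\cap\partial U\mid v(x)\ge v(a)-\eta\}$ and a small $\varepsilon<\eta/2$.

The function $v\circ\psi+h$ is subharmonic and bounded above on $\psi^{-1}(U)$, and is at most $v(a)-\eta+\varepsilon$ at finite boundary points. Each component of $\psi^{-1}(U)$ lies in a half-plane, so this bound holds in the interior by the Phragm\'en-Lindel\"of principle. This contradicts (ii). \qed

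The next proposition is proved in Section \ref{sec:pp2}.

\begin{proposition}\label{prop:sink}
Every non-real periodic point in $M$ is attracting.
\end{proposition}

Assume from now on that there is a non-real periodic point $s_+\in M$, and put $s_-=\sigma(s_+)$. We may suppose that both points are fixed. Let $B_\pm$ be their basins and put $B=B_+\cup B_-$. Since $\sigma$ exchanges the two basins, $B$ contains no real point. We write $\HH$ and $\HH_-$ for the upper and lower half-planes.

\begin{proposition}\label{prop:basin}
We have $K\setminus\Sigma\subset B$. After exchanging $s_+$ and $s_-$ if necessary, $\psi(\HH)\subset B_+$ and $\psi(\HH_-)\subset B_-$. Moreover, $\psi(\R)\subset\supp\mu$.
\end{proposition}
\pf Let $u_0$ be a function that is smooth off $\{s_\pm\}$ and equals $\log\|z\|$ in local coordinates at these two points. For a large constant $c$, the function $u=u_0+c\,\phi$ satisfies $dd^cu\ge-c(T^++T^-)$ by (\ref{eq:phi}). Hence $u\circ F^n\circ\psi$ is subharmonic on $\C\setminus\R$ for all $n$.

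Put $Z=K\setminus B$. The functions $u\circ F^n$ are uniformly bounded above on $K$ and uniformly bounded on $Z$, and they tend to $-\infty$ locally uniformly on $B$. Since $\psi(\C)$ is dense in $K$, Lemma \ref{lem:crit} applies with $h$ a small multiple of $u\circ F^n\circ\psi$, for $n$ large. As $s_+\in K\setminus Z$, Proposition \ref{prop:rigid} (2) gives $Z\subset\Sigma$.

The second assertion follows from Lemma \ref{lem:null} and the symmetry of $\psi$. If $\psi^*T^+$ vanished on an open interval $I\subset\R$, then $\psi$ would be null on the connected set $\HH\cup I\cup\HH_-$, and its image there would lie in one basin. So $\psi^*T^+$ has support $\R$, and Lemma \ref{lem:leaf} gives the last assertion. \qed

The last ingredient is proved in Section \ref{sec:pp3}.

\begin{proposition}\label{prop:exp}
The curve $\psi(\R)$ is dense in $\Lambda=K\cap\Sigma$. There are constants $c_1,c_2>0$ such that $\|DF^nv\|\ge c_1e^{c_2n}\|v\|$ for all $n\ge0$ and all vectors $v$ tangent to $\psi(\R)$.
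\end{proposition}

\noindent{\it Proof of Theorem \ref{thm:main1}}. Assume that there is a non-real periodic point in $M$. Passing to limits in Proposition \ref{prop:exp}, we find at each point of $\Lambda$ a tangent line $E^u$ such that
\[
\|DF^{j+n}v\|\ge c_1e^{c_2n}\|DF^jv\|\qquad(v\in E^u,\ j\in\Z,\ n\ge0).
\]
This line is unique, since otherwise the backward iterates would contract volume at that point. The condition is closed and invariant, so $E^u$ is a continuous invariant line field. Since $|\det DF|<1$, the quotient bundle $TX/E^u$ is uniformly contracted, and the usual graph transform gives a contracted invariant complement $E^s$. Hence $\Lambda$ is hyperbolic.

By Poincar\'e recurrence and (P5), we have $\supp\mu\subset\Lambda$. The reverse inclusion follows from Propositions \ref{prop:basin} and \ref{prop:exp}. Mixing and the density of periodic points now follow from (P3). Real orbits in $M$ converge to $K\cap\Sigma$. This proves (2).

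The non-wandering set of $F|_M$ lies in $K\subset\Lambda\cup B$, which gives (3). In particular $s_\pm$ are the only non-real periodic points in $M$, so they are fixed by the square of the original automorphism.

The basin of an attracting fixed point is biholomorphic to $\C^2$. Every orbit in $M\setminus B$ converges to $\Lambda$. The set $\Lambda$ is locally maximal, and it is not an attractor in $X$ because $\psi(\HH)\subset B$. So its stable set has measure zero by \cite[Theorem 4.11]{Bo}. Thus $B$ has full measure. Every Fatou component then meets $B_+$ or $B_-$, and by normality it is contained in that basin. This proves (1). \qed

\section{Coxeter Automorphisms with a Cuspidal Cubic}\label{sec:cox}
We use the following description from \cite[\S\S0--3]{BK}. For $n\ge10$, let $\lambda=\lambda_n>1$ be the largest root of
\[
\chi_n(t)=t^{n-2}(t^3-t-1)+t^3+t^2-1,
\]
and put
\[
f(x,y)=\Bigl(y,\frac{y+a}{x+b}\Bigr),\qquad a=\frac{\lambda-\lambda^3-\lambda^4}{(1+\lambda)^2},\qquad b=\frac{1-\lambda^5}{\lambda^2+\lambda^3}.
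\]
This map preserves a cuspidal cubic. Blowing up $n$ real points on the smooth locus of the cubic lifts $f$ to the automorphism $F=F_n$, and $\chi_n$ is the characteristic polynomial of $F^*$. The strict transform $C$ of the cubic is the polar divisor of a $2$-form $\Omega$ without zeros, and $F^*\Omega=\lambda^{-1}\Omega$. The map $F$ has maximal real entropy by \cite[Theorem B]{BK} or \cite[Theorem A]{DK}.

\medskip
\noindent{\it Proof of Theorem \ref{thm:main2}}. First we show that $Y=C$. Since $\chi_n'(1)=9-n\ne0$, every invariant class is a multiple of $[C]$. If there were another irreducible periodic curve, the sum $Z$ of the curves in its orbit would be a positive multiple of $C$ in cohomology. Then $Z\cdot C<0$, as $C^2=9-n$. This is impossible because $C$ is not a component of $Z$.

On the smooth locus of $C$, the map $F$ is an affine contraction, and the cusp is fixed. The multipliers are $(\lambda^2,\lambda^3)$ at the cusp and $(\lambda^{-1},\lambda^{n-3})$ at the other fixed point \cite[Proposition 2.8]{U}. Hence $F$ is dissipative by Lemma \ref{lem:diss}.

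A direct substitution shows that $f$ exchanges $(x_1,x_2)$ and $(x_2,x_1)$, where $x_1,x_2$ are the roots of
\[
x^2+(b+1)x+(b+1-a)=0.
\]
The equation $\chi_n(\lambda)=0$ gives $\lambda^3<\lambda+1$. Hence $\lambda^5<\lambda^3+\lambda^2$ and $-1<b<0$. Also $a<0$. The discriminant $(b+1)(b-3)+4a$ is therefore negative, and we have a non-real cycle of period two. It lies in $M$, since the two periodic points on $C$ are real.

Theorem \ref{thm:main1} now applies. Together with the two hyperbolic fixed points on $C$, it gives Axiom A and the stated non-wandering set. There are no cycles, because orbits can pass between basic sets only in the order source, saddle, $\Lambda$, sinks. \qed

The Galois conjugates of $F_n$ with determinant on the unit circle have rotation domains \cite[Theorem B]{BK}. Theorem \ref{thm:main2} gives information on all of their periodic points.

\begin{corollary}
Let $G$ be any Galois conjugate of $F_n$. No multiplier of a periodic point of $G$ is a root of unity. For every $j\ge1$, the map $G^j$ has exactly $2+\mathrm{Tr}\,(G^{j*}|_{H^2})$ distinct fixed points.
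\end{corollary}
\pf An automorphism of the field $\C$ carries the periodic points of $G$ and their multipliers to those of $F_n$, which are hyperbolic. The count is then the Lefschetz formula. \qed

\section{Automorphisms Preserving a Star of Curves}\label{sec:star}
In this section we prove Theorem \ref{thm:main3}. By (\ref{eq:rho}), the equation (\ref{eq:rec}) keeps its form when one M\"obius transformation is applied to all of the $x_j$ and $p_i$. So the point $\infty$ plays no special role.

Blow up $\PP^1\times\PP^1$ at the points $(p_i,p_i)$. On the $i$-th exceptional curve use the coordinate $t=(x_0-p_i)/(x_0-x_1)$, and put
\[
t_{i,l}=\frac{\delta^l-\delta^{m_i}}{1-\delta^{m_i}}\qquad(0\le l\le m_i).
\]
Blow up the points $t=t_{i,l}\in(0,1)$ for $1\le l\le m_i-1$. Denote the resulting surface by $X$ and the new exceptional curves by $E_{i,l}$. Let $S$, $L_i$, $E_{i,0}$ and $E_{i,m_i}$ be the strict transforms of the diagonal, the $i$-th exceptional curve, $\{x_1=p_i\}$ and $\{x_0=p_i\}$, respectively. If $\Phi_j$ is the class of a fiber of $x_j$, then for each $i$ we have
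\begin{equation}\label{eq:lin}
\begin{gathered}
\Phi_0=L_i+\sum_{l=1}^{m_i}E_{i,l},\qquad \Phi_1=L_i+\sum_{l=0}^{m_i-1}E_{i,l},\\
\Phi_0+\Phi_1=S+\sum_{j=1}^k\Bigl(L_j+\sum_{l=1}^{m_j-1}E_{j,l}\Bigr).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:lift}
The map $f$ lifts to an automorphism $F$ of $X$ that fixes $S$ pointwise, preserves each $L_i$, and sends $E_{i,l}$ to $E_{i,l+1}$ for $0\le l<m_i$.
\end{lemma}
\pf Put $u=1/(x_0-x_1)$ and $R(x)=\sum_j\rho_j/(x-p_j)$. Then
\[
x_0\circ f=x_1,\qquad u\circ f=R(x_1)+\delta u.
\]
Thus $f$ maps the fibers of $x_1$ isomorphically to those of $x_0$ away from the $p_i$, and it fixes $S=\{u=\infty\}$ pointwise.

Let $\Delta$ be a small disk about $p_i$. The set $\{x_0\in\Delta\}$ is the blowup of $\Delta\times\PP^1$, with coordinates $(x_0,t)$, at the points $(p_i,t_{i,l})$ with $1\le l\le m_i$. Similarly, $\{x_1\in\Delta\}$ is the blowup of $\Delta\times\PP^1$, with coordinates $(x_1,t)$, at the points $(p_i,t_{i,l})$ with $0\le l<m_i$. We have
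\[
t\circ f=(x_1-p_i)R(x_1)+\delta(t-1).
\]
So $f$ is an isomorphism between the two products. Over $p_i$ it is the map $t\mapsto\rho_i-\delta+\delta t$, which sends $t_{i,l}$ to $t_{i,l+1}$. \qed

We shall use the numbers $e_{i,l}=\delta^l(1-\delta)/(1-\delta^{m_i})$. By (\ref{eq:rho}), they satisfy
\begin{equation}\label{eq:e}
\sum_{l=1}^{m_i}e_{i,l}=\delta,\qquad \sum_{l=0}^{m_i-1}e_{i,l}=1,\qquad \sum_{i=1}^k\sum_{l=1}^{m_i-1}e_{i,l}=1+\delta.
\end{equation}

\begin{lemma}\label{lem:stardiss}
We have $\lambda=1/\delta$ and $Y=S\cup L_1\cup\dots\cup L_k$, and $F$ is dissipative.
\end{lemma}
\pf The classes $\Phi_0$, $\Phi_1$, $L_i$ and $E_{i,l}$ with $1\le l<m_i$ form a basis of $H^2(X;\R)$. Define a class $\theta$ by requiring its intersection numbers with them to be $\delta$, $1$, $0$ and $e_{i,l}$, respectively. By (\ref{eq:lin}) and (\ref{eq:e}), we get $\theta\cdot S=0$ and $\theta\cdot E_{i,l}=e_{i,l}$ for all $0\le l\le m_i$. The curves $S$, $L_i$ and $E_{i,l}$ with $l<m_i$ span $H^2(X;\R)$, so Lemma \ref{lem:lift} gives $F^*\theta=\delta\theta$. Hence $\lambda=1/\delta$, and no $E_{i,l}$ is periodic.

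Let $Z$ be the sum over the orbit of an irreducible periodic curve other than $S$ and the $L_i$. The number $a_i=Z\cdot E_{i,l}$ is independent of $l$. Put $b_i=Z\cdot L_i\ge0$ and $d=Z\cdot\Phi_0$. By (\ref{eq:lin}), we have $d=Z\cdot\Phi_1=b_i+m_ia_i$ and
\[
2d\ge\sum_i\bigl(b_i+(m_i-1)a_i\bigr)\ge d\sum_i(1-1/m_i).
\]
Hence $d=0$, and $Z$ is contracted in $\PP^1\times\PP^1$. This is impossible, so $Y$ is as stated.

The form $\Omega=dx_0\wedge du=dx_0\wedge dx_1/(x_0-x_1)^2$ has divisor $-2S-\sum_iL_i$, and $F^*\Omega=\delta\Omega$. On $S$ the multipliers are $(1,\delta^{-1})$. On $L_i\setminus S$ the map is an affine contraction. Its fixed point is $t=-\delta^{m_i}/(1-\delta^{m_i})$, where the multipliers are $\delta$ and $(x_1-p_i)/(x_0-p_i)=1-1/t=\delta^{-m_i}$. So Lemma \ref{lem:diss} applies. \qed

The next lemma follows the homological method of Diller-Kim \cite{DK}.

\begin{lemma}\label{lem:real}
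If the $p_i$ are real, then $F$ has maximal real entropy.
\end{lemma}
\pf Orient $\PP^1(\R)$. For a real $1$-cycle $c$ in $\Sigma\setminus Y$, let $d_j$ be the degree of $x_j$ on $c$, and let $a_{i,l}$ be the signed number of crossings of $c$ with $E_{i,l}$. A crossing counts positively if $x_0$ increases (for $l\ge1$) or if $x_1$ decreases (for $l<m_i$). The two rules agree when both apply, since $x_1-p_i=(1-1/t)(x_0-p_i)$ and $0<t_{i,l}<1$. Counting the solutions of $x_0=p_i$, of $x_1=p_i$ and of $x_0=x_1$, we obtain
\begin{equation}\label{eq:a}
d_0=\sum_{l=1}^{m_i}a_{i,l},\qquad -d_1=\sum_{l=0}^{m_i-1}a_{i,l},\qquad d_0-d_1=\sum_{i=1}^k\sum_{l=1}^{m_i-1}a_{i,l}.
\end{equation}
Moreover $a_{i,l+1}(F_*c)=-a_{i,l}(c)$, because $x_0\circ F=x_1$.

Over each arc between consecutive points $p_i$, the surface $\Sigma\setminus Y$ is a strip. Each $E_{i,l}$ with $l\ge1$ joins the two strips adjacent to $p_i$. Hence any array $(a_{i,l})_{l\ge1}$ whose sum over $l$ is independent of $i$ comes from a real cycle. Choose $c$ with $a_{i,l}=e_{i,l}$ for $l\ge1$. By (\ref{eq:e}) and (\ref{eq:a}), the same equality holds for $l=0$. By induction, $a_{i,l}(F^n_*c)=(-\lambda)^ne_{i,l}$ for all $n\ge0$, and so $d_0(F^n_*c)=(-\lambda)^n\delta$.

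Thus the length of some closed real curve grows with exponential rate at least $\log\lambda$. Yomdin's theorem \cite{Y} gives $h_{\rm top}(F|_\Sigma)\ge\log\lambda$. \qed

\noindent{\it Proof of Theorem \ref{thm:main3}}. The first assertion follows from Lemmas \ref{lem:lift} and \ref{lem:stardiss}. Indeed, $\rho_i\ge\delta/(1+\delta)$ gives $\lambda+2+\lambda^{-1}\ge k$, and hence $\lambda>k-3$.

Let the $p_i$ be real. Since $2\rho_i<2\delta<1+\delta$, the function
\[
z\longmapsto\sum_i\rho_i\log\frac{|z-p_i|^2}{\mathrm{Im}\,z}
\]
tends to $+\infty$ at the boundary of $\HH$, including at $\infty$. Let $z$ be a point where it is minimal; this is the conformal barycenter of \cite{DE}. Then $(1+\delta)/(z-\bar z)=R(z)$, which says that $f$ exchanges $(z,\bar z)$ and $(\bar z,z)$. By Lemma \ref{lem:real}, the second alternative of Theorem \ref{thm:main1} holds.

Finally, the surfaces and their automorphisms vary holomorphically with the $p_i$, and the trapping region in Lemma \ref{lem:diss} can be chosen locally uniformly. In this region the real map satisfies Axiom A and has no cycles. The last assertion is therefore a case of the $\Omega$-stability theorem \cite{Sh}. \qed

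These families have $k-3$ moduli, since the points $S\cap L_i$ on the fixed curve $S$ recover the $p_i$ up to a M\"obius transformation. When $k=3$ we have $S^2=-1$. Contracting $S$ to a source then gives an automorphism that satisfies Axiom A on a whole smooth surface.

\section{Proof of Proposition \ref{prop:rigid}}\label{sec:pp1}
We first locate the supports of the Green currents.

\begin{lemma}\label{lem:supp}
We have $K\subset\supp T^-$ and $\supp T^+\not\subset K$.
\end{lemma}
\pf Suppose that $T^-=0$ on a ball centered at $a\in K$, and let $g^+$ be a potential of $T^+$ there. By (\ref{eq:phi}), the functions $\phi\circ F^{-n}+\lambda^{-n}g^+$ are psh on the ball. They are uniformly bounded above, and they are bounded below at $a$. But they tend to $-\infty$ outside $K$, that is, almost everywhere. This contradicts the sub-mean value inequality.

Next suppose that $T^+=0$ on a bidisk in which $Y=\{z_1=0\}$, and let $g^-$ be a potential of $T^-$ there. Let $c>0$ be the least coefficient of $D$. The functions $\phi\circ F^n+\lambda^{-n}g^--c\log|z_1|$ are psh. By the maximum principle in $z_1$, we get $\phi\circ F^n\le C+c\log|z_1|$ on a smaller bidisk, with $C$ independent of $n$. However, $\liminf_n\phi(F^n(x))\ge\min_K\phi$ for every $x\in M$. Taking $x$ close to $Y$ gives a contradiction. \qed

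We use the following finite energy theorem of Forn\ae ss-Sibony \cite{FS}, in the form stated in \cite[\S2.1]{DNS}. A positive $dd^c$-closed $(1,1)$-current $R$ on a compact K\"ahler surface can be written as
\[
R=\alpha+\partial S+\overline{\partial S}+dd^cu,
\]
where $\alpha$ is smooth and closed, $S$ has bidegree $(0,1)$, and $\bar\partial S\in L^2$. In particular, $\bar\partial R=\partial\beta$ for a $(0,2)$-form $\beta$ of class $L^2$.

\medskip
\noindent{\it Proof of Proposition \ref{prop:rigid} (1)}. We claim that $Z$ carries no nonzero positive $dd^c$-closed $(1,1)$-current. Suppose that $R$ is such a current. Its class $\{R\}$ is orthogonal to the components of $Y$, since its support is disjoint from $Y$. Hence
\[
\{R\}\cdot(\theta^++\theta^-)=\langle R,\omega\rangle>0.
\]

Assume that $\{R\}\cdot\theta^+>0$. The classes of the currents $R_n=\lambda^{-n}F^n_*R$ converge to a positive multiple of $\theta^-$, so their masses are bounded. The $L^2$ norm of a $(0,2)$-form is invariant under automorphisms, so $\bar\partial R_n=\lambda^{-n}\partial F^n_*\beta\to0$. Every limit of the $R_n$ is thus closed, and by (P2) it is a positive multiple of $T^-$. Lemma \ref{lem:supp} gives $K\subset\supp T^-\subset Z$, a contradiction. If $\{R\}\cdot\theta^->0$, the same argument for $F^{-1}$ gives $\supp T^+\subset Z\subset K$, again a contradiction. This proves the claim.

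We conclude by Sullivan's duality argument \cite{Su}. The positive $(1,1)$-currents of mass one on $Z$ form a compact convex set, disjoint from the closed subspace of $dd^c$-closed currents. By the Hahn-Banach theorem, some smooth real $(1,1)$-form is positive on the former and vanishes on the latter. This form is positive definite at every point of $Z$, and it is a limit of forms $dd^cv$ with $v$ smooth. One such $v$ is strictly psh near $Z$. \qed

\noindent{\it Proof of Proposition \ref{prop:rigid} (2)}. Suppose that $Z\setminus\Sigma\neq\emptyset$, and let $Z'$ be its closure. Take $v$ as in (1). Replacing $v$ by $v+v\circ\sigma$, we may assume that it is $\sigma$-invariant. The maximum of $v$ on $Z'$ must be attained at a real point. Choose coordinates $z\in\C^2$ centered there, in which $\sigma(z)=\bar z$. We have
\[
v(z)=v(0)+\mathrm{Re}\,g(z)+H(z)+o(\|z\|^2),
\]
where $H$ is a positive definite Hermitian form and $g$ is a polynomial with $g(0)=0$. The coefficients of $g$ are real by $\sigma$-invariance. Hence there are $c,r>0$ such that $\mathrm{Re}\,g\le-c\|z\|^2$ on $Z'\cap\overline U$, where $U=\{\|z\|<r\}$.

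For $b\in\R^2$, put $g_b(z)=g(z)+b_1z_1+b_2z_2$. If $b$ is small, then $\mathrm{Re}\,g_b\le-cr^2/2$ on $Z'\cap\partial U$. Consider the compact set $W=g_b(Z'\cap\overline U)$ and one of the two quadrants
\[
G=\{w\in\C\mid \mathrm{Re}\,w>-cr^2/2,\ \pm\mathrm{Im}\,w>0\}.
\]
A point of $Z'\cap\overline U$ that is mapped into $G$ is non-real and lies in $U$.

We claim that $W\cap G=\emptyset$. Otherwise $G$, being connected and unbounded, contains a boundary point of $W$. We can then choose $w_1\in G\setminus W$ closer to $W$ than to $\partial G$. For small $\varepsilon>0$, the function $-\log|g_b-w_1|+\varepsilon\|z\|^2$ attains its maximum over $Z'\cap\overline U$ at a point mapped into $G$. This contradicts the local maximum property of $Z\setminus\Sigma$.

It follows that $\mathrm{Im}\,g_b=0$ on a neighborhood of $0$ in $Z'$ that does not depend on the small vector $b$. Varying $b$, we see that all points of this neighborhood are real. This contradicts the definition of $Z'$. \qed

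\section{Proof of Proposition \ref{prop:sink}}\label{sec:pp2}
Suppose that $s\in M\setminus\Sigma$ is periodic and not attracting. We may assume that it is fixed. Since $F$ is dissipative, its multipliers satisfy $|\alpha|\ge1>|\nu|$. Its strong stable manifold $W^{ss}(s)$ is parametrized by a map $\gamma:\C\to M$ with $F(\gamma(z))=\gamma(\nu z)$. The first lemma is an argument from \cite[\S9]{BLS}; its use at semi-neutral points goes back to \cite{DL}.

\begin{lemma}\label{lem:meet}
The curves $W^{ss}(s)$ and $W^u(p)$ have an isolated intersection.
\end{lemma}
\pf As in Lemma \ref{lem:leaf}, homogeneity gives $\gamma^*T^+=0$, and Liouville's theorem for $\phi\circ\gamma$ gives $\gamma^*T^-\ne0$. So (P4) provides currents $R_n$, carried by $W^{ss}(s)$, that converge to $cT^+$ with $c>0$.

In a bidisk about $p$, the local unstable manifolds of the horseshoe near $W^u_{\rm loc}(p)$ form a Cantor family of disjoint graphs $\Delta_\xi=\{z_2=\varphi_\xi(z_1)\}$. Each is a limit of disks in $W^u(p)$. On a transversal, choose a probability measure $d\xi$ on this Cantor set that gives mass $O(r^\epsilon)$ to disks of radius $r$, for some $\epsilon>0$. The holonomy is bi-H\"older, so the psh function
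\[
G=\int\log|z_2-\varphi_\xi(z_1)|\,d\xi
\]
is continuous. By Lemma \ref{lem:leaf} and the continuity of slices, $\int\chi'\,T^+\wedge dd^cG>0$ for a suitable cutoff function $\chi'$. Using (P4), we get
\[
\langle R_n,\chi'dd^cG\rangle=\langle dd^c(\chi'R_n),G\rangle\longrightarrow c\int\chi'\,T^+\wedge dd^cG>0.
\]
Hence $W^{ss}(s)$ meets uncountably many of the $\Delta_\xi$. Only countably many of them can share an open piece with it, so it has an isolated intersection with some $\Delta_\xi$. By Hurwitz's theorem, this intersection persists for the nearby disks in $W^u(p)$. \qed

Let $\psi(z_0)$ be such an intersection. Its orbit converges to $s$, so $z_0\notin\R$. The maps $g_n=F^n\circ\psi$ are null on $\C\setminus\R$. Let $\mathcal L$ be the set of their subsequential limits there as $n\to\infty$. By Lemma \ref{lem:null} it is compact and nonempty. It is invariant under $g\mapsto F^{\pm1}\circ g$, and $F\circ g(z)=g(\kappa z)$ for $g\in\mathcal L$.

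\begin{lemma}\label{lem:stable}
The point $s$ is Lyapunov stable, and some $g\in\mathcal L$ is nonconstant near $z_0$ and satisfies $g(z_0)=s$.
\end{lemma}
\pf Take a small bidisk about $s$ in which $W^{ss}_{\rm loc}(s)=\{z_1=0\}$. By the strong stable manifold theorem \cite{Sh}, there is a smaller neighborhood $U$ of $s$ with the following property. Each point whose forward orbit stays in $U$ lies on a graph $\{z_1=\varphi(z_2)\}$ across the bidisk, which is contracted at a uniform exponential rate. These graphs vary continuously, and any two are equal or disjoint.

By normality, there are a disk $\Delta$ about $z_0$ and an integer $n_0$ such that $g_n(\overline\Delta)\subset U$ for all $n\ge n_0$. Shrinking $\Delta$, we may assume that $z_0$ is the only zero of $z_1\circ g_{n_0}$ in $\overline\Delta$. The graphs through $g_{n_0}(\partial\Delta)$ then avoid $\{z_1=0\}$, and they wind around it a positive number of times. Hence the graphs through $g_{n_0}(\overline\Delta)$ cover a neighborhood $O$ of $s$.

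The iterates of $F$ are therefore bounded, and thus equicontinuous, on $O$. So $s$ is Lyapunov stable. Every $g\in\mathcal L$ sends $z_0$ to $s$. If all of them were constant near $z_0$, the iterates would converge to $s$ uniformly on $O$, contrary to $|\alpha|\ge1$. \qed

\noindent{\it Proof of Proposition \ref{prop:sink}}. Let $A\subset K$ be the closure of the union of the images of all $g\in\mathcal L$. It is invariant under $F^{\pm1}$ and $\sigma$.

We first check that $A\ne K$. A point of $A$ close to $s$ is a limit of accumulation points of forward orbits that come close to $s$. By Lyapunov stability, its whole orbit stays near $s$. On the other hand, the points $g_n(z_0)\in K$ converge to $s$, and their backward orbits converge to $p$. So they are not in $A$ for large $n$.

Since $s\in A\setminus\Sigma$, Proposition \ref{prop:rigid} (2) shows that $A\setminus\Sigma$ is not a local maximum set. Thus a strictly psh function $v$ has a local maximum on $A$ at some $b\notin\Sigma$, and we may assume that this maximum is strict. We have $b\ne s,\sigma(s)$, because $A$ contains nonconstant disks through these points. Put $c=v(b)$. For a small $\varepsilon>0$, define $w=\max\{v,c-\varepsilon\}$ on a small ball about $b$, and $w=c-\varepsilon$ elsewhere. Then $w$ is continuous and psh near $A$, it satisfies $\max_Aw=c$, and it equals $c-\varepsilon$ near $s$ and $\sigma(s)$.

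Consider the function
\[
h(z)=\max_{g\in\mathcal L}w(g(z))\qquad(z\in\C\setminus\R).
\]
It is continuous and subharmonic, with $\sup h=c$ and $h(\kappa z)=h(z)$. Let $Z$ be the set of all limits of sequences $\psi(z_j)$ with $h(z_j)\to c$. This set is closed and $F(Z)=Z$. It contains $b$, since $b$ is a limit of points $g(z)$, and $g(z)$ is a limit of points $\psi(\kappa^nz)$ with $h(\kappa^nz)\ge w(g(z))$.

For each compact $C\subset K\setminus Z$, the supremum of $h$ over the points mapped into $C$ is less than $c$. Hence Lemma \ref{lem:crit} applies with large multiples of $h-c$, and $Z\setminus\Sigma$ is a local maximum set. Proposition \ref{prop:rigid} (2) now gives $Z\cup\sigma(Z)=K$. So $Z$ contains $s$ or $\sigma(s)$. But by Lyapunov stability, $h(z)=c-\varepsilon$ whenever $\psi(z)$ is close to either point. This is a contradiction. \qed

\section{Proof of Proposition \ref{prop:exp}}\label{sec:pp3}
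We show that suitably rescaled parametrizations of $W^u(p)$ form a compact family of immersions. This is the quasi-expansion scheme of Bedford-Smillie \cite{BS1}, with a different normalization.

Choose a closed ball $V_+\subset B_+$ about $s_+$ with $F(V_+)\subset V_+$, and put $V=V_+\cup\sigma(V_+)$. Define the {\it depth} of a point by
\[
\ell(x)=\sup\{n\in\Z\mid x\in F^n(V)\}\in\Z\cup\{\pm\infty\}.
\]
Then $\ell\circ F=\ell+1$, and $\ell$ is upper semicontinuous. It equals $-\infty$ on $\Lambda$, and $+\infty$ only at $s_\pm$. By Proposition \ref{prop:basin}, any neighborhood of $\Lambda$ contains $K\cap\{\ell\le-n\}$ for all large $n$.

Put $\tau=\ell\circ\psi$. For $w=x+ir\in\HH$, define
\[
\psi_w(z)=\psi(x+rz),\qquad N(w)=\max_{|z|\le1}\ell(\psi_w(z)).
\]
Both $\tau(w)$ and $N(w)$ are finite, and both increase by $1$ when $w$ is replaced by $\kappa w$. Let $d$ be the hyperbolic distance on $\HH$.

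\begin{lemma}\label{lem:lip}
There is $L\ge1$ such that $|\tau(w)-\tau(w')|\le L(1+d(w,w'))$ for all $w,w'\in\HH$.
\end{lemma}
\pf It suffices to bound $\tau(w')-\tau(w)$ from below when $d(w,w')\le1$. By dilation, we may assume that $\tau(w)=0$. The maps $\psi_w|_\HH$ are null and send $i$ into $V$. By Lemma \ref{lem:null} they form a normal family, and every limit maps $\HH$ into $B$. So the images of the closed hyperbolic unit ball about $i$ all lie in one compact subset of $B$, on which $\ell$ is bounded below. \qed

\begin{lemma}\label{lem:normal}
For each constant $C$, the holomorphic maps from a disk to $K\cap\{\ell\le C\}$ form a normal family.
\end{lemma}
\pf A fixed negative iterate of $F$ moves this set into a compact neighborhood of $\Lambda$ on which the squared distance to $\Sigma$ is strictly psh. Such a neighborhood contains no entire curve, so Zalcman's lemma applies. \qed

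The main estimate says that the depth in a disk is controlled by the depth at its top point.

\begin{lemma}\label{lem:top}
There is $C_0$ such that $\tau(w)\le N(w)\le\tau(w)+C_0$ for all $w\in\HH$.
\end{lemma}
\pf The first inequality is clear. For the second, fix $\beta>\max\{L,1/\log\kappa\}$. Call $w=x+ir$ {\it good} if
\[
N(x+2ir)\le N(w)+\beta\log2+1.
\]

We first show that $N-\tau$ is bounded by a constant $C_1$ on good points. By dilation, it is enough to consider good points with $N(w)=0$. The corresponding maps $\psi_w$ are normal on $\{|z|<2\}$ by Lemma \ref{lem:normal}, and on $\C\setminus\R$ by Lemma \ref{lem:null}. Any limit $g$ takes a value in $V$ at some point of the closed unit disk. This point is not real, because $V\cap\Sigma=\emptyset$, and by symmetry we may take it in $\HH$. Lemma \ref{lem:null} then gives $g(i)\in B$. Hence $\tau(w)$ is bounded below, as required.

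Now let $w$ be arbitrary. The relation $\tau(\kappa z)=\tau(z)+1$ gives $\tau(z)\le C+\log^+|z|/\log\kappa$. Since $\log|w'|\le d(w',i)$, the function $w'\mapsto N(w')-\beta\,d(w',w)$ is bounded above on $\HH$. Choose a point $w_1$ at which it is within $1$ of its supremum. Then $w_1$ is good. By Lemma \ref{lem:lip},
\begin{align*}
\tau(w)&\ge\tau(w_1)-L-L\,d(w_1,w)\\
&\ge N(w_1)-\beta\,d(w_1,w)-C_1-L\ \ge\ N(w)-1-C_1-L.
\end{align*}
This proves the lemma. \qed

Fix $x\in\R$. The depth $\tau(x+ir)$ tends to $-\infty$ as $r\to0$. By Lemma \ref{lem:top}, it tends to $+\infty$ as $r\to\infty$. By Lemma \ref{lem:lip}, we can therefore choose $r(x)>0$ with $|\tau(x+ir(x))|\le L$. Lemma \ref{lem:top} also shows that $\tau(x+ir)\ge-L-C_0$ for $r\ge r(x)$. Using Lemma \ref{lem:lip} again, we obtain
\begin{equation}\label{eq:scale}
\tau(x+ir)\le-n,\quad n>L+C_0\quad\Longrightarrow\quad r(x)/r\ge e^{n/L-2}.
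\end{equation}

\begin{lemma}\label{lem:imm}
The maps $\psi_{x+ir(x)}$, $x\in\R$, form a normal family on $\C$, and the numbers $r(x)\|\psi'(x)\|$ are bounded above and away from zero.
\end{lemma}
\pf By Lemmas \ref{lem:lip} and \ref{lem:top}, the depth of these maps on $\{|z|\le R\}$ is at most $C_0+2L+L\log R$ for $R\ge1$. So they are normal by Lemma \ref{lem:normal}. It remains to show that $g'(0)\ne0$ for every limit $g=\lim g_j$ of such maps.

We have $g(0)\in\Sigma$ and $g(i)\in B_+$. Thus $g$ is nonconstant, and Lemma \ref{lem:null} gives $g(\HH)\subset B_+$ and $g(\HH_-)\subset B_-$. Suppose that $g'(0)=0$. In a chart about $g(0)$, the maps
\[
Q_j(z,z')=\frac{g_j(z)-g_j(z')}{z-z'}\in\C^2
\]
have no zeros, because the $g_j$ are injective immersions. Their limit $Q$ vanishes at $(0,0)$. An isolated zero of a holomorphic map $\C^2\to\C^2$ persists under perturbation. Hence $Q$ vanishes on a curve through $(0,0)$, and this curve is not the diagonal.

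A nonconstant coordinate of $g-g(0)$ is a power of a local coordinate at $0$. So the curve has a branch $z'=\zeta z+O(z^2)$, where $\zeta\ne1$ is a root of unity. This branch contains a pair with $z\in\HH$ and $z'\in\HH_-$. Then $g(z)=g(z')\in B_+\cap B_-$, which is impossible. \qed

\noindent{\it Proof of Proposition \ref{prop:exp}}. Let $a\in\Lambda$, and choose points $z_j=x_j+iy_j$ with $\psi(z_j)\to a$. Then $\tau(z_j)\to-\infty$, so $y_j/r(x_j)\to0$ by (\ref{eq:scale}). By the normality in Lemma \ref{lem:imm}, $\psi(x_j)\to a$. Hence $\psi(\R)$ is dense in $\Lambda$.

For $x\in\R$, put $r_n=\kappa^{-n}r(\kappa^nx)$. Then $\tau(x+ir_n)\le L-n$. By Lemma \ref{lem:imm} and (\ref{eq:scale}), there is $c>0$ such that
\[
\frac{\|DF^n\psi'(x)\|}{\|\psi'(x)\|}=\frac{\kappa^n\|\psi'(\kappa^nx)\|}{\|\psi'(x)\|}\ge c\,\frac{r(x)}{r_n}\ge c\,e^{n/L-3}
\]
for all $n>2L+C_0$. Decreasing the constant takes care of the remaining values of $n$. \qed

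\end{document}
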